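\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand\bR{\mathbb{R}}
\newcommand\bE{\mathbb{E}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\cL{\mathcal{L}}
\newcommand\av[1]{\langle #1\rangle}

\begin{document}

\title[Pathwise uniqueness for systems of SPDEs]{A sharp condition for pathwise uniqueness for systems of nonlinear stochastic partial differential equations driven by space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
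We determine the moduli of continuity of $\sigma$ which guarantee pathwise uniqueness for the system of $n\geq2$ equations
\[
u_t=u_{xx}+\sigma(u)\dot B,\qquad t>0,\ x\in(0,1),
\]
with zero boundary data, where $\dot B$ is an $\bR^n$-valued space-time white noise. Pathwise uniqueness holds for all $\sigma$ with a given concave modulus $h$ if and only if
\[
\int_0^1\frac{r^3}{h(r)^4}\,dr=\infty .
\]
For instance, $h(r)=r\log^{\alpha}(1/r)$ is allowed exactly when $\alpha\leq1/4$. Hence the Mytnik--Perkins theorem, which allows H\"older exponents above $3/4$ for one equation, fails for two equations at every exponent below $1$.

Ellipticity does not improve the condition. Whenever the integral converges, we construct $\sigma:\bR^n\to SO(n)$ with modulus $h$ for which the system is unique in law but has no strong solution, for any initial function and on any time interval.
\end{abstract}

\subjclass[2020]{60H15, 35R60}
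\keywords{Systems of stochastic partial differential equations, space-time white noise, pathwise uniqueness, strong solution, Osgood condition}
\maketitle

\section{Introduction}

This article concerns pathwise uniqueness for the system
\begin{equation}\label{main}
du=(au_{xx}+bu_x+cu)\,dt+\sigma(u)\,dB_t,\quad t>0,\ x\in I\,;\qquad u(0,\cdot)=u_0,
\end{equation}
with zero boundary data. Here $I=(0,1)$, $u$ takes values in $\bR^n$, $\sigma$ is an $n\times n$ matrix, and $B_t$ is a cylindrical Brownian motion on $L_2(I;\bR^n)$. The model case is
\begin{equation}\label{heat}
du=u_{xx}\,dt+\sigma(u)\,dB_t .
\end{equation}

For $n=1$, unique solvability is known far beyond the Lipschitz theory of \cite{Walsh}. If $\sigma(u)=|u|^\gamma$, solutions on the circle are global for $1\le\gamma<3/2$ by \cite{Mueller} and for $\gamma=3/2$ by \cite{Salins}. Han and Kim \cite{HK} treated $1\le\gamma<3/2$ on $I$ with random coefficients, and we adopt their setting. Below $\gamma=1$ the difficulty is uniqueness. Mytnik and Perkins \cite{MP} proved pathwise uniqueness on $\bR$ for H\"older continuous $\sigma$ of order $\gamma>3/4$, and Li, Xiong and Yang \cite{LXY} recently reached $\gamma=3/4$. For $\gamma<3/4$ uniqueness fails among signed solutions \cite{MMP}, and for $\gamma=1/2$ it fails even among nonnegative ones \cite{SBM}. If $\sigma$ is bounded and nondegenerate, uniqueness in law holds on the circle for every positive exponent \cite{Han2}.

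The proofs of pathwise uniqueness use the order of the real line, through the Yamada--Watanabe argument in \cite{MP} and through a comparison principle in \cite{LXY}. For systems, Y.~Han \cite{Han1} proved uniqueness in law on the circle when $\sigma$ is uniformly elliptic and H\"older continuous of order greater than $2/3$. We know of no earlier result which decides whether some H\"older exponent below $1$ gives pathwise uniqueness for systems, with or without ellipticity.

We prove that none does, and we find the exact condition. For $n\geq 2$, pathwise uniqueness holds for all $\sigma$ with concave modulus of continuity $h$ if and only if
\begin{equation}\label{osgood}
\int_0^1\frac{r^3}{h(r)^4}\,dr=\infty .
\end{equation}
If \eqref{osgood} fails, we give two counterexamples. The first is $du=u_{xx}dt+h(|u|)dB_t$, which then has a nonzero solution starting from zero. In the second, $\sigma(u)$ is a rotation. Every solution then has the law of the solution to the linear equation with additive noise, and yet no solution is a function of $B$.

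Sufficiency follows from an energy estimate, and the main work is necessity. The difference $w$ of two solutions satisfies $dw=w_{xx}dt+g\,dB_t$. Suppose $|g|\geq\beta|w|$ with $\beta$ large. Then the second moment of $w$ grows at a rate of order $\beta^4$, but this is also true for $n=1$, so moments cannot decide the question. We show that the \emph{logarithm} of the size of $w$ grows at this rate if $g$ acts in at least two directions. For $n=2$ the noise alone does not give such growth, because $\log|z|$ is harmonic in the plane. We therefore measure $w$ by the $L_{1/2}$ quasi-norm of its local averages. The noise increases the logarithm of this quantity unless $w$ is close to a point mass, and in that case the heat flow increases it. Lemma \ref{key} makes this quantitative, uniformly in the averaging scale and up to the boundary.

Several other ingredients have precedents. For ordinary stochastic equations, the difference between one and several dimensions goes back to \cite{WY}. Coefficients which oscillate on many scales were used to exclude strong solutions in \cite{Barlow,HR}. The integral in \eqref{osgood} is the one governing uniqueness for Volterra equations with kernel $t^{-1/2}$ \cite{Grip}, and the exponent $1/4$ appears in a growth condition in \cite{DKZ}. Lemma \ref{equi} is an estimate of the kind used in \cite{CG}, and Lemma \ref{local} is a version of the improved regularity near zeros found in \cite{MPS}. The passage from nonuniqueness to the absence of strong solutions follows \cite{Cherny}.

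The following notation is used below. For a matrix $g$, $|g|$ is the Hilbert--Schmidt norm and $\|g\|$ is the operator norm. The standard basis of $\bR^n$ is $e_1,\dots,e_n$. By $\cC$ we denote the space of continuous vector-valued functions on $[0,1]$ vanishing at $0$ and $1$. We write $|w|_0$ for the supremum norm and $[w]_\alpha$ for the H\"older seminorm. The Lebesgue measure of $J$ is $|J|$, and $G_t(x,y)$ is the Dirichlet heat kernel of $I$. The letter $N$ stands for positive constants whose value may change.

\section{Main result}

All filtrations satisfy the usual conditions. Put $\cL u=au_{xx}+bu_x+cu$, and let $\cL^*$ be its formal adjoint.

\begin{definition}
A solution to \eqref{main} is a continuous adapted $\cC$-valued process $u$, defined together with $B$ on some filtered probability space, such that for every $\phi\in C_c^\infty(I;\bR^n)$, almost surely for all $t$,
\begin{equation}\label{weak}
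(u(t),\phi)=(u_0,\phi)+\int_0^t(u(s),\cL^*\phi)\,ds+\int_0^t(\sigma(u(s))^T\phi,dB_s).
\end{equation}
A solution with nonrandom $u_0$ is \emph{strong} if it is adapted to the augmented filtration of $B$. \emph{Pathwise uniqueness} holds if any two solutions on the same filtered space, with the same $B$ and $u_0$, are indistinguishable.
\end{definition}

Since $u$ vanishes on $\partial I$, a cut-off argument extends \eqref{weak} to all $\phi\in W^2_2(I)$ vanishing on $\partial I$. An equation with a given process $g$ in place of $\sigma(u)$ is understood in the same way.

By a \emph{modulus} we mean a continuous, concave, nondecreasing function $h$ on $[0,\infty)$ with $h(0)=0$ and $h(r)>0$ for $r>0$. The function $\beta(r):=h(r)/r$ is then nonincreasing, and the integral in \eqref{osgood} equals $\int_0^1r^{-1}\beta(r)^{-4}dr$. We say that $\sigma$ \emph{has modulus} $h$ if
\[
|\sigma(z)-\sigma(z')|\leq h(|z-z'|),\qquad\forall\,z,z'\in\bR^n.
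\]

\begin{assumption}\label{ass}
(i) The $n\times n$ matrices $a,b,c$ are predictable functions of $(\omega,t,x)$. Their $C^2(I)$ norms are bounded uniformly in $(\omega,t)$, and $z\cdot az\geq\delta_0|z|^2$ for some constant $\delta_0>0$.

(ii) The matrix $\sigma=\sigma(\omega,t,x,z)$ is predictable, is bounded at $z=0$, and has modulus $h$ for each $(\omega,t,x)$.
\end{assumption}

\begin{theorem}\label{thm1}
Let $n\geq1$, and let Assumption \ref{ass} and \eqref{osgood} hold. Then pathwise uniqueness holds for \eqref{main}.
\end{theorem}

Our main result is the converse.

\begin{theorem}\label{thm2}
Let $n\geq2$, and let $h$ be a modulus with $\int_0^1r^3h(r)^{-4}dr<\infty$.

(i) The equation
\begin{equation}\label{iso}
du=u_{xx}\,dt+h(|u|)\,dB_t
\end{equation}
with $u_0=0$ has a solution such that, almost surely, $\sup_{s\leq t}|u(s)|_0>0$ for all $t>0$. Thus both pathwise uniqueness and uniqueness in law fail.

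(ii) There is a function $\sigma:\bR^n\to SO(n)$ with modulus $h$ such that, for every $u_0\in\cC$, equation \eqref{heat} has the following properties.
\begin{itemize}
\item[(a)] A solution exists, and every solution has the same law as the solution to $du=u_{xx}dt+dB_t$ with initial data $u_0$.
\item[(b)] For every $t_0>0$ there are two solutions, driven by the same $B$, which coincide on $[0,t_0]$ and almost surely do not coincide on any longer interval $[0,t]$.
\item[(c)] There is no strong solution on $[0,T]$, for any $T>0$.
\end{itemize}
\end{theorem}

\begin{corollary}
Let $n\geq2$, $\alpha\geq0$, and let $h$ be a modulus equal to $r\log^\alpha(1/r)$ near zero. Pathwise uniqueness holds for \eqref{heat} for all $\sigma$ with modulus $h$ if and only if $\alpha\leq1/4$. Moreover, there is a single $\sigma$ with $\sigma\sigma^T=\mathrm{Id}$, H\"older continuous of every order below $1$, for which \eqref{heat} has no strong solution.
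\end{corollary}

\begin{proof}
Near zero the integrand in \eqref{osgood} is $r^{-1}\log^{-4\alpha}(1/r)$. For the last claim take $\alpha=1$ in Theorem \ref{thm2}(ii).
\end{proof}

\begin{remark}
By Theorem \ref{thm2}(i), the complex equation $du=u_{xx}dt+|u|^\gamma dB_t$, driven by complex white noise, has a nonzero solution starting from zero for every $\gamma\in(0,1)$. For the real equation on $\bR$ this happens only when $\gamma<3/4$ \cite{LXY,MMP,MP}.
\end{remark}

\begin{remark}
Both examples use at least two independent noises. We make no claim of necessity for systems driven by a single scalar white noise.
\end{remark}

\section{Auxiliary results}

We first record standard facts, which follow from Kolmogorov's criterion and the usual compactness argument. See \cite[Chapter 3]{Walsh} and \cite{GG,MPS,Shiga}.

\begin{lemma}\label{standard}
Let $\sigma$ be a nonrandom continuous matrix-valued function of at most linear growth, not necessarily square.

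(i) For every initial law on $\cC$, equation \eqref{heat} has a solution, and every solution satisfies the mild form of the equation. If $|u_0|_0\le1$, then for each $p$, $\sup_{t\leq1,x}\bE|u(t,x)|^p$ is bounded independently of the solution.

(ii) If $g$ is predictable and $\sup_{t\leq1,x}\bE|g(t,x)|^p<\infty$ for all $p$, then $Z(t,x)=\int_0^t\int_IG_{t-s}(x,y)g(s,y)B(dy\,ds)$ satisfies
\begin{equation}\label{holder}
|Z(t,x)-Z(s,y)|\leq K\big(|t-s|^{1/2}+|x-y|\big)^{0.49},\qquad s,t,x,y\in[0,1],
\end{equation}
with probability tending to $1$ as $K\to\infty$. The rate depends only on the moment bounds.

(iii) If the initial laws of solutions $(u^j,B^j)$ converge weakly, then a subsequence converges in law, locally uniformly in time, to a solution with the limiting initial law.
\end{lemma}

The rest of this section is deterministic. We work on a long interval $(0,\ell)$, $\ell\geq\ell_0$, where $\ell_0\geq10$ is a large absolute constant. \emph{The constants $N$ in this section do not depend on $\ell$.}

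Define
\[
\chi(s)=c_0\big[(1+s^2)^{-2}+(1+|s|)e^{-|s|}\big],\qquad p=\chi^{1/2},\qquad \kappa=2\int_\bR\frac{(p')^2}{p}\,ds,
\]
where $c_0$ is chosen so that $\int p=1$. The function $\chi$ is even, belongs to $C^2$, and is comparable to $(1+|s|)^{-4}$. Also,
\begin{equation}\label{chi}
|\chi'|+|\chi''|\leq\frac{N\chi}{1+|s|},\qquad
\hat\chi(\xi)=c_0\Big[\frac\pi2(1+|\xi|)e^{-|\xi|}+\frac4{(1+\xi^2)^2}\Big].
\end{equation}
For $y\in[0,\ell]$ put
\[
\mathsf d(y)=\min\{1,y,\ell-y\},\qquad\zeta(y)=\int_0^y\mathsf d(s)\,ds .
\]
Then $|\zeta^{-1}(J)|\leq|J|+2$ for every interval $J$. Let $\rho>0$ be the principal Dirichlet eigenfunction given by
\[
\rho''+\kappa\,\mathsf d^2\rho=\Lambda\rho,\qquad\rho(0)=\rho(\ell)=0,\qquad\max\rho=1 .
\]
Our test functions are indexed by $x\in\bR$:
\[
\phi_x(y)=\rho(y)\chi(x-\zeta(y)),\qquad V_x(y)=\phi_x''(y)/\phi_x(y).
\]
They belong to $W^2_\infty(0,\ell)$ and vanish at both ends. The choice of $\rho$ makes the average in (ii) below independent of $y$.

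\begin{lemma}\label{weights}
(i) We have $\kappa/2\leq\Lambda\leq\kappa$, $\rho\geq\mathsf d/(N\ell)$, and
\begin{equation}\label{riccati}
-\sqrt\kappa-\frac1{\ell-y}\leq\frac{\rho'(y)}{\rho(y)}\leq\sqrt\kappa+\frac1y .
\end{equation}
(ii) We have $|V_x|\leq N$, $\int_0^\ell V_x^2\,dy\leq N$, and for almost every $y$,
\begin{equation}\label{mean}
\int_\bR V_x(y)\,p(x-\zeta(y))\,dx=\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
(i) Using $\sin(\pi y/\ell)$ in the Rayleigh quotient gives $\kappa-N\ell^{-2}\leq\Lambda\leq\kappa$. The function $\rho'/\rho$ satisfies $(\rho'/\rho)'\leq\kappa-(\rho'/\rho)^2$. Comparison with $\sqrt\kappa+1/(y-\varepsilon)$ gives the upper bound in \eqref{riccati}. The lower bound follows because $\rho$ is symmetric about $\ell/2$.

On $(0,\ell/2)$ the function $\rho''$ changes sign at most once, from positive to negative, and $\rho'(0)>0=\rho'(\ell/2)$. Hence $\rho$ increases there. It is concave on $[1,\ell/2]$, so $\rho(2)\geq2/\ell$. For $y\leq2$, \eqref{riccati} gives $\rho(y)\geq y\rho(2)/N$.

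(ii) With $\chi$ and its derivatives evaluated at $x-\zeta(y)$,
\[
V_x=\Lambda-\kappa\,\mathsf d^2+\frac{\chi''}{\chi}\,\mathsf d^2-\frac{\chi'}{\chi}\Big(\mathsf d'+2\,\mathsf d\,\frac{\rho'}\rho\Big).
\]
The function $\Lambda-\kappa\mathsf d^2$ is bounded, and is $O(\ell^{-2})$ on $[1,\ell-1]$. By \eqref{chi} and \eqref{riccati}, the other terms are bounded by $N(1+|x-\zeta(y)|)^{-1}$. This proves both bounds. Finally, $\int p\chi'/\chi=2\int p'=0$ and $\int p\chi''/\chi=2\int(p''+(p')^2/p)=\kappa$, which yields \eqref{mean}.
\end{proof}

For a continuous vector-valued function $f$ on $[0,\ell]$, define
\[
m_x=\int_0^\ell\phi_xf\,dy,\qquad F=\int_\bR|m_x|^{1/2}dx .
\]
Call $f$ \emph{admissible} if $\inf_x(1+|x|)^4|m_x|>0$. In this case let $\av{\cdot}$ denote the average in $x$ with respect to the probability measure $\nu(dx)=F^{-1}|m_x|^{1/2}dx$, and put
\[
X_x(y)=\phi_x(y)\frac{m_x}{|m_x|^2},\qquad\bar X(y)=\av{X(y)},\qquad\psi(y)=\av{|X(y)-\bar X(y)|^2},
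\]
\[
\cD=\int_0^\ell f\cdot\av{VX}\,dy,\qquad\cG=\int_0^\ell|f|^2\psi\,dy .
\]
The number $\cD$ is the derivative of $2\log F$ along the heat flow. The It\^o correction will be bounded below by a multiple of $\cG$.

\begin{lemma}\label{key}
For admissible $f$ we have $|\cD-\Lambda|\leq N\cG^{1/2}$. Consequently, for an absolute constant $N_1$,
\begin{equation}\label{keyineq}
\cD\geq\kappa/4-N_1\cG .
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1}. Let $\pi_y(dx)=p(x-\zeta(y))dx$. Since $|m_x||X_x(y)|=\rho(y)p^2(x-\zeta(y))$,
\begin{equation}\label{tilt}
\pi_y=\frac{|X(y)|^{1/2}}{\av{|X(y)|^{1/2}}}\,\nu .
\end{equation}
If $\bar X(y)\neq0$, put $R=(|X|/|\bar X|)^{1/2}$. Then
\begin{equation}\label{R}
|R-1|\leq|R^2-1|\leq|X-\bar X|/|\bar X| .
\end{equation}
Write $\|\cdot\|_1$ for the $L_1$ distance between densities. We get
\[
\|\nu-\pi_y\|_1=\av{|1-R/\av R|}\leq2\av{|R-1|}\leq2\psi^{1/2}/|\bar X| .
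\]
This distance is always at most $2$, and $\av{|X|^2}=\psi+|\bar X|^2$. Therefore, for all $y\in(0,\ell)$,
\begin{equation}\label{tv}
\|\nu-\pi_y\|_1\leq3\big(\psi(y)/\av{|X(y)|^2}\big)^{1/2}.
\end{equation}
Let $S=\{y\in(0,\ell):36\psi(y)\leq\av{|X(y)|^2}\}$. For $y,y'\in S$ we have $\|\pi_y-\pi_{y'}\|_1\leq1$. Since $\|p-p(\cdot-s)\|_1\to2$ as $|s|\to\infty$, it follows that $|\zeta(y)-\zeta(y')|\leq N$. Thus $|S|\leq N$, and
\begin{equation}\label{two}
\int_S|f|\psi^{1/2}dy\leq N\cG^{1/2},\qquad\int_{S^c}|f|^2\av{|X|^2}\,dy\leq36\,\cG .
\end{equation}

{\bf Step 2}. For every $x$ we have $\int_0^\ell f\cdot X_x\,dy=1$. Hence
\begin{equation}\label{split}
\cD-\Lambda=\int_Sf\cdot\av{(V-\Lambda)X}\,dy+\int_{S^c}f\cdot\av{VX}\,dy-\Lambda\int_{S^c}f\cdot\bar X\,dy .
\end{equation}
On $S$ we have $\bar X\neq0$, and $\av{(V-\Lambda)R}=0$ by \eqref{mean} and \eqref{tilt}. Also $|X-R\bar X|\leq2|X-\bar X|$ by \eqref{R}. Thus
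\[
|\av{(V-\Lambda)X}|=|\av{(V-\Lambda)(X-R\bar X)}|\leq N\psi^{1/2},
\]
and the first term in \eqref{split} is bounded by $N\cG^{1/2}$. The same bound holds for the second term, by the Cauchy--Schwarz inequality, Lemma \ref{weights}(ii) and \eqref{two}.

{\bf Step 3}. Denote the last integral in \eqref{split} by $H$. For every $x$,
\[
H=1-\int_Sf\cdot\bar X\,dy=\int_{S^c}f\cdot X_x\,dy+\int_Sf\cdot(X_x-\bar X)\,dy .
\]
Take square roots and average in $x$. By Jensen's inequality and \eqref{two},
\[
|H|^{1/2}\leq F^{-1}\int_\bR\|1_{S^c}\phi_xf\|_{L_1}^{1/2}dx+N\cG^{1/4}.
\]
For $j\in\mathbb Z$, let $q_j$ be the $L_2$ norm of $1_{S^c}\rho f$ over $\zeta^{-1}([j,j+1))$, a set of measure at most $3$. Then
\[
\|1_{S^c}\phi_xf\|_{L_1}^{1/2}\leq N\sum_j\frac{q_j^{1/2}}{(1+|x-j|)^2},
\]
while $q_j\leq N\|1_{S^c}\phi_xf\|_{L_2}$ for $x\in[j,j+1)$. Consequently,
\begin{align*}
F^{-1}\int_\bR\|1_{S^c}\phi_xf\|_{L_1}^{1/2}dx
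&\leq NF^{-1}\sum_jq_j^{1/2}\leq NF^{-1}\int_\bR\|1_{S^c}\phi_xf\|_{L_2}^{1/2}dx\\
&=N\Big\langle\Big(\int_{S^c}|f|^2|X|^2dy\Big)^{1/4}\Big\rangle\leq N\cG^{1/4}.
\end{align*}
Hence $|H|\leq N\cG^{1/2}$, which proves the first claim. Young's inequality and $\Lambda\geq\kappa/2$ give \eqref{keyineq}.
\end{proof}

The next lemma lets us use a lower bound on the noise which holds only on a fixed fraction of each short interval.

\begin{lemma}\label{ainf}
Let $f$ be admissible and $\alpha\in(0,1)$. If $J\subset(0,\ell)$ is an interval with $|J|\leq1$, and $E\subset J$ satisfies $|E|\geq\alpha|J|$, then
\[
|J|\sup_J\psi\leq N(\alpha)\int_E\psi\,dy .
\]
\end{lemma}

\begin{proof}
Put $f_1=\psi^{1/2}/\rho$ and $f_2=\av{|X|^2}^{1/2}/\rho$. By \eqref{chi}, for $y,y'\in J$,
\[
\Big|\frac{X_x(y)}{\rho(y)}-\frac{X_x(y')}{\rho(y')}\Big|\leq N|\zeta(y)-\zeta(y')|\,\frac{|X_x(y)|}{\rho(y)} .
\]
Hence $f_2(y')\leq Nf_2(y)$ and $\sup_Jf_1\leq f_1(y)+Nf_2(y)|\zeta(J)|$. Comparing the masses of the half-line $(-\infty,\zeta(y))$, we find $|\zeta(y)-\zeta(y')|\leq N\|\pi_y-\pi_{y'}\|_1$. Thus \eqref{tv} gives
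\[
f_2(y)|\zeta(y)-\zeta(y')|\leq N\big(f_1(y)+f_1(y')\big).
\]
If $|y-y'|\geq\alpha|J|/4$, then $|\zeta(J)|\leq N(\alpha)|\zeta(y)-\zeta(y')|$, because $\zeta'=\mathsf d$ is nonnegative and concave. For such $y,y'$ we obtain $\sup_Jf_1\leq N(\alpha)(f_1(y)+f_1(y'))$. It follows that $\sup_Jf_1\leq2N(\alpha)f_1(y)$ outside a set of diameter at most $\alpha|J|/4$.

By \eqref{riccati}, $\sup_J\rho\leq N(\alpha)\rho(y)$ if $y$ is at distance at least $\alpha|J|/4$ from both ends of $J$. Therefore $\sup_J\psi\leq N(\alpha)\psi(y)$ on a subset of $E$ of measure at least $\alpha|J|/4$, and the claim follows.
\end{proof}

Splitting $(0,\ell)$ into the sets $\zeta^{-1}([j,j+1))$, we see that $|f|\leq2$ implies $|m_x|\leq N$ and $F\leq N_0\ell$, with an absolute constant $N_0$. For $w\in\cC$, take $f(y)=w(y/\ell)$ and define
\[
\Phi_\ell(w)=2\log\frac{F}{N_0\ell}.
\]
Then $\Phi_\ell(w)\leq0$ if $|w|_0\leq2$. Adjoining a component to $w$ can only increase $\Phi_\ell(w)$.

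\begin{lemma}\label{interp}
If $0\neq w\in\cC$ and $[w]_{1/4}\leq1$, then $\Phi_\ell(w)\geq164\log|w|_0-N\log\ell$.
\end{lemma}

\begin{proof}
Let $r=|w|_0\leq1$. There are a unit vector $e$ and an interval $J\subset(0,\ell)$ of length $r^4/8$ on which $e\cdot f\geq r/2$. The set $\zeta(J)$ contains an interval of length $\eta=r^8/128$. Take a smooth $\varphi\geq0$ supported in it, with $\int\varphi=\eta$ and $\|\varphi\|_{W_2^4}\leq N\eta^{-4}$. By \eqref{chi}, $\varphi=\chi*\varphi_1$ with $\|\varphi_1\|_{L_2}\leq N\eta^{-4}$. Using $\rho\geq\zeta'/(N\ell)$ and $\int|m_x|^2dx\leq NF$, we get
\[
\frac{r\eta}{N\ell}\leq\int_0^\ell\varphi(\zeta)\rho\,e\cdot f\,dy=\int_\bR\varphi_1(x)\,e\cdot m_x\,dx\leq N\eta^{-4}F^{1/2}.
\]
Thus $r^{41}\leq N\ell F^{1/2}$, and it remains to take logarithms.
\end{proof}

\section{The case of a divergent integral}

\begin{proof}[Proof of Theorem \ref{thm1}]
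Let $w=u-\bar u$ be the difference of two solutions with the same data. Then $w(0)=0$ and $dw=\cL w\,dt+g\,dB_t$ with $|g|\leq h(|w|)$. Put $\tau=\inf\{t:|w(t)|_0\geq1\}$.

{\bf Step 1}. For $\mu\geq1$, let $R_\mu=(\mu^2-\partial_x^2)^{-1}$ with zero boundary data. Its kernel satisfies $R_\mu(y,y)\leq1/(2\mu)$. Define
\[
Q_\mu(w)=\mu^2(w,R_\mu w)=\sum_{j\geq1}\frac{\mu^2}{\mu^2+\pi^2j^2}\,|w_j|^2,
\]
where $w_j$ are the sine coefficients of $w$. This quantity increases with $\mu$.

The function $\phi=R_\mu w$ satisfies $\phi''=\mu^2\phi-w$ and $\mu^4\|\phi\|_{L_2}^2+\mu^2\|\phi'\|_{L_2}^2=Q_\mu(w)$. Hence, with $N$ independent of $\mu$,
\[
(w,\cL^*\phi)\leq-\delta_0\|w\|_{L_2}^2+N\|w\|_{L_2}Q_\mu(w)^{1/2}\leq-\frac{\delta_0}2\|w\|_{L_2}^2+NQ_\mu(w).
\]
Apply It\^o's formula to the partial sums of the series, stop at $\tau$, and take expectations. The partial sine sums of $\phi$ converge boundedly in $W_2^2$, so we may pass to the limit and get
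\[
\frac d{dt}\bE Q_\mu(w(t\wedge\tau))=\bE\,1_{t<\tau}\Big[2\mu^2(w,\cL^*\phi)+\mu^2\int_IR_\mu(y,y)|g|^2dy\Big].
\]
For every $r>0$ we have $|g|^2\leq\beta(r)^2(|w|^2+r^2)$. Take $r=2^{-k}$ and $\mu=\mu_k:=1+\beta(2^{-k})^2/\delta_0$. Then $y_k(t):=\bE Q_{\mu_k}(w(t\wedge\tau))$ satisfies
\[
y_k'\leq N\mu_k^2\,(y_k+4^{-k}),\qquad y_k(0)=0,\qquad y_{k-1}\leq y_k .
\]

{\bf Step 2}. If $y_k\leq4^{-k}$ on $[0,s]$, then Gronwall's inequality gives $y_{k-1}\leq4^{-k+1}$ on $[0,s+(2N\mu_k^2)^{-1}]$. Starting from $s=0$ at an index $K$ and iterating downwards, we obtain
\[
y_j(t)\leq4^{-j}\qquad\text{for}\quad t\leq\frac1{2N}\sum_{k=j+1}^K\mu_k^{-2}.
\]
By \eqref{osgood} the sum diverges as $K\to\infty$. Thus $y_1(t)\leq y_j(t)\leq4^{-j}$ for all $t$ and $j$. Hence $w(t\wedge\tau)=0$, and so $\tau=\infty$ and $w=0$.
\end{proof}

\section{The case of a convergent integral}

This section is devoted to Theorem \ref{thm2}. Both examples rest on the following bound, which does not deteriorate as the initial data tend to zero.

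\begin{lemma}\label{escape}
Let $\beta$ be a positive nonincreasing function on a right neighborhood of zero, with $\int_{0+}r^{-1}\beta(r)^{-4}dr<\infty$. Let $\alpha,\varepsilon\in(0,1)$. Then the following holds for all sufficiently small $r_*>0$.

Suppose $dw=w_{xx}dt+g\,dB_t$ with nonrandom $w(0)\neq0$. Let $T\leq1$ be a stopping time such that, for $t<T$:
\begin{itemize}
\item[(A)] $g$ is bounded by a constant, and $|g|^2\geq2\|g\|^2$;
\item[(B)] $|w(t)|_0\leq r_*$ and $[w(t)]_{1/4}\leq1$;
\item[(C)] every $y$ with $r:=|w(t,y)|>0$ lies in an open interval $J\subset I$ such that $|J|\leq r$, $|w(t)|\leq2r$ on $J$, and $|g(t)|\geq\alpha r\beta(r)$ on a subset of $J$ of measure at least $\alpha|J|$.
\end{itemize}
Then $\bE T\leq\varepsilon$.
\end{lemma}

\begin{proof}
We may assume that $w(0)$ satisfies (B), since otherwise $T=0$. For $\eta\in(0,1)$, put
\[
\tilde w(t,y)=\big(w(t,y),\ \eta e^{-\pi^2t}\sin\pi y\big).
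\]
This process satisfies the same equation, with a zero row adjoined to $g$, and (A) is preserved. For a given $\ell$, we use the notation of Section 3 with $f(y)=\tilde w(t,y/\ell)$. In integrals over $(0,\ell)$, the functions $w$ and $g$ are also evaluated at $(t,y/\ell)$.

The last component gives $|m_x|\geq\eta(1+|x|)^{-4}/N(\ell)$, while $\phi_x+|\phi_x''|\leq N(\ell)(1+|x|)^{-4}$. Thus $f$ is admissible, and
\begin{equation}\label{reg}
\eta^2\int_0^\ell\psi\,dy\leq\frac{\eta^2}F\int_0^\ell\!\!\int_\bR\phi_x^2|m_x|^{-3/2}dx\,dy\leq\frac{N(\ell)\,\eta^{1/2}}{F}.
\end{equation}

{\bf Step 1}. It\^o's formula. Let $A=gg^T$. The process $m_x$ has drift $\ell^2\int_0^\ell\phi_x''f\,dy$, and the covariation rate of $m_x$ and $m_{x'}$ is $\ell\int_0^\ell\phi_x\phi_{x'}A\,dy$. Apply It\^o's formula to $|m_x|^{1/2}$. Up to time $T$, all coefficients are bounded by a constant times $(1+|x|)^{-2}$, so the stochastic Fubini theorem allows integration in $x$. We find that $dF/F$ has drift and quadratic variation rate
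\[
\frac{\ell^2}2\cD+\frac\ell4\int_0^\ell\big\langle|X|^2\operatorname{tr}A-\tfrac32X\cdot AX\big\rangle dy,\qquad\frac\ell4\int_0^\ell\bar X\cdot A\bar X\,dy,
\]
respectively. Hence, for a square integrable martingale $M$,
\[
d\Phi_\ell(\tilde w)=\Big(\ell^2\cD+\frac\ell2\int_0^\ell\Gamma\,dy\Big)dt+dM,
\]
where, with $X'=X-\bar X$,
\[
\Gamma=\big\langle|X'|^2\operatorname{tr}A-\tfrac32X'\cdot AX'\big\rangle+\big(|\bar X|^2\operatorname{tr}A-2\bar X\cdot A\bar X\big).
\]
Condition (A) says that $2\|A\|\leq\operatorname{tr}A$, so $\Gamma\geq|g|^2\psi/4$. By \eqref{keyineq} and \eqref{reg}, the drift of $\ell^{-2}\Phi_\ell(\tilde w)$ is at least
\begin{equation}\label{drift}
\frac\kappa4-N_1\int_0^\ell|w|^2\psi\,dy+\frac1{8\ell}\int_0^\ell|g|^2\psi\,dy-\frac{N(\ell)\,\eta^{1/2}}F .
\end{equation}

{\bf Step 2}. Absorption. Suppose $t<T$ and $|w(t)|_0\leq r_1\leq1/\ell$. For an interval $J$ from (C), Lemma \ref{ainf} applies to $\ell J$ and gives
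\[
\int_{\ell J}|w|^2\psi\,dy\leq4r^2|\ell J|\sup_{\ell J}\psi\leq N(\alpha)\beta(r_1)^{-2}\int_{\ell J}|g|^2\psi\,dy .
\]
Each compact subset of $\{w(t)\neq0\}$ is covered by finitely many such intervals. In a minimal subcover, no point lies in more than two of them. Therefore, with $N_2=N_2(\alpha)$,
\begin{equation}\label{absorb}
\int_0^\ell|w|^2\psi\,dy\leq N_2\beta(r_1)^{-2}\int_0^\ell|g|^2\psi\,dy .
\end{equation}

{\bf Step 3}. Choice of the scale. For large $k$ put
\[
r_k=e^{-2^k},\qquad\ell_k=\min\Big\{\frac{\beta(r_k)^2}{8N_1N_2},\,2^k\Big\},\qquad\gamma_k=400\sum_{j\geq k}2^j\ell_j^{-2}.
\]
Since $2^{k-1}\beta(r_k)^{-4}\leq\int_{r_k}^{r_{k-1}}r^{-1}\beta(r)^{-4}dr$, the series converges. Thus $\gamma_k\to0$ and $\ell_k\to\infty$. Fix a large $k_0$, depending only on $\beta,\alpha,\varepsilon$, and let $r_*\leq r_{k_0}$. For $K>k_0$ and $t\leq T$, define
\[
Y_k=\ell_k^{-2}\Phi_{\ell_k}(\tilde w)+\gamma_k,\qquad\Psi=\max_{k_0\leq k\leq K}Y_k .
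\]
Then $Y_k\leq\gamma_k$ and $\Psi\leq\gamma_{k_0}$. By Lemma \ref{interp}, we can fix $K$, depending on $w(0)$ but not on $\eta$, so that $\Psi(0)\geq Y_K(0)\geq-\gamma_{k_0}$.

Let $k(t)$ be the least index at which the maximum is attained. We claim that
\begin{equation}\label{active}
|w(t)|_0\leq r_{k(t)},\qquad t<T .
\end{equation}
If $k(t)=k_0$, this follows from (B). If $k=k(t)>k_0$, then $Y_{k-1}\leq Y_k\leq\gamma_k$, which means $\Phi_{\ell_{k-1}}(\tilde w)\leq-200\cdot2^k$. Lemma \ref{interp} gives $164\log|w(t)|_0\leq-200\cdot2^k+Nk$, and \eqref{active} follows when $k_0$ is large.

{\bf Step 4}. Let $T'=T\wedge\inf\{t:\Psi(t)\leq-\kappa/8\}$. Take $t<T'$ and $k=k(t)$, and consider \eqref{drift} with $\ell=\ell_k$. By \eqref{active} and \eqref{absorb}, the sum of its two middle terms is nonnegative. Since $Y_k>-\kappa/8$ and $k\le K$, the quantity $F$ is bounded below by a positive constant independent of $\eta$. Hence, for small $\eta$, the drift of $Y_k$ is at least $\kappa/8$.

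Tanaka's formula, applied successively to the maxima, gives $d\Psi\geq\sum_k1_{k(t)=k}\,dY_k$. Therefore
\[
-\gamma_{k_0}+\frac\kappa8\bE T'\leq\bE\Psi(T')\leq\gamma_{k_0}-\frac\kappa8P(T'<T).
\]
As $T\leq1$, we conclude that $\bE T\leq\bE T'+P(T'<T)\leq16\gamma_{k_0}/\kappa$. This is at most $\varepsilon$ for large $k_0$.
\end{proof}

We now construct the coefficient of Theorem \ref{thm2}(ii) for $n=2$. Let $\beta(r)=h(r)/r$, $q=5/4$, and for $k\geq5$ put
\[
\lambda_k=e^{q^k},\qquad\delta_k=\lambda_k^{-3/2}.
\]
Then $\lambda_{k+1}=\lambda_k^{5/4}\geq2\lambda_k$. As in Step 3 above, the convergence of the integral gives $\sum_jq^j\beta(1/\lambda_j)^{-4}<\infty$. Define $\beta_k>0$ by
\[
\beta_k^{-4}=\sum_{j\geq5}\min\{(9/8)^{j-k},2^{j-k}\}\,\beta(1/\lambda_j)^{-4}.
\]
Since $9/8<q<2$, we have
\begin{equation}\label{betak}
\beta_k\leq\beta(1/\lambda_k),\qquad\frac98\leq\Big(\frac{\beta_{k+1}}{\beta_k}\Big)^4\leq2,\qquad\sum_kq^k\beta_k^{-4}<\infty .
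\end{equation}
For a small constant $\varepsilon_0>0$, let
\begin{equation}\label{sigma}
\theta(z)=\varepsilon_0\sum_{k\geq5}\frac{\beta_k}{\lambda_k}(\sin\lambda_kz_1+\sin\lambda_kz_2),\qquad
\sigma=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}.
\end{equation}
By \eqref{betak}, $\beta_j$ increases geometrically and $\beta_j/\lambda_j$ decreases geometrically. Thus, if $r=|z-z'|\in(1/\lambda_{k+1},1/\lambda_k]$, then
\begin{equation}\label{mod}
|\theta(z)-\theta(z')|\leq2\varepsilon_0\sum_j\beta_j\min\{r,2/\lambda_j\}\leq N\varepsilon_0\beta_kr\leq N\varepsilon_0h(r).
\end{equation}
For $r>1/\lambda_5$ the left side is at most $N\varepsilon_0\beta_5/\lambda_5\leq N\varepsilon_0h(r)$. We fix $\varepsilon_0$ so small that $|\theta|\leq1$ and $\sigma$ has modulus $h$. Since $\beta_k\leq N\log\lambda_k$, we also have
\begin{equation}\label{compare}
|\theta(z)-\theta(z')|\leq|\sigma(z)-\sigma(z')|\leq N\min\{1,|z-z'|^{0.99}\}.
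\end{equation}

The increments of $\theta$ have no pointwise lower bound. To verify (C), we show that on intervals of length $2\delta_k$ a solution oscillates over many periods of $\sin\lambda_kz_1$, while a small difference of solutions is nearly constant.

Let $\Xi_j$ be the set of nonzero vectors $\pm\lambda_je_m\pm\lambda_{j'}e_{m'}$ with $5\leq j'\leq j$ and $m,m'\in\{1,2\}$. It has at most $16j$ elements, and their lengths lie between $\lambda_j/2$ and $2\lambda_j$.

\begin{lemma}\label{equi}
Let $v$ be the $\bR^2$-valued solution to $dv=v_{xx}dt+dB_t$, $v(0)=u_0\in\cC$, and let $t_0>0$. With probability tending to $1$ as $k_1\to\infty$, the following holds for all $t\in[t_0,t_0+1]$:
\begin{equation}\label{E}
\Big|\frac1{|J|}\int_Je^{i\xi\cdot v(t,y)}dy\Big|\leq\lambda_j^{-1/8}
\end{equation}
whenever $j\geq k\geq k_1$, $\xi\in\Xi_j$, and $J\subset I$ is an interval of length $2\delta_k$.
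\end{lemma}

\begin{proof}
The components of $v(t)$ are independent Gaussian processes. Their sine coefficients are independent, with variances $(1-e^{-2\pi^2l^2t})/(2\pi^2l^2)$, $l\ge1$. For $t\geq t_0$, their covariance therefore dominates a positive multiple of the covariance of the Brownian bridge.

Take $y_1<\dots<y_{2p}$ in $J$ and signs $s_l=\pm1$ with $\sum s_l=0$. The integer-valued function $\Sigma(y)=\sum_ls_l1_{y<y_l}$ is supported in $J$, and takes an odd value on each $(y_{2l-1},y_{2l})$. Since $|J|\leq1/2$,
\[
N\operatorname{Var}\Big(\sum_ls_lv_1(t,y_l)\Big)\geq\int_I\Sigma^2-\Big(\int_I\Sigma\Big)^2\geq\frac12\sum_{l=1}^p(y_{2l}-y_{2l-1}).
\]
Expanding the power and integrating the Gaussian characteristic function, we get
\[
\bE\Big|\frac1{|J|}\int_Je^{i\xi\cdot v(t,y)}dy\Big|^{2p}\leq N(p,t_0)\,(|J||\xi|^2)^{-p}\leq N(p,t_0)\lambda_j^{-p/2}.
\]
Thus the average exceeds $\lambda_j^{-1/8}/2$ in modulus with probability at most $N\lambda_j^{-p/4}$.

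Restrict $t$ and the center of $J$ to grids of mesh $\lambda_j^{-10}$. Including $k$ and $\xi$, there are at most $Nj^2\lambda_j^{20}$ choices. For $p=100$, the Borel--Cantelli lemma shows that all these averages are at most $\lambda_j^{-1/8}/2$ for large $j$. On $[t_0,t_0+1]$ the process $v$ is almost surely H\"older continuous in time of order $1/5$, uniformly in $y$. Hence passing to the nearest grid point changes an average by at most $N(\omega)/\lambda_j$, and \eqref{E} follows.
\end{proof}

\begin{lemma}\label{local}
Suppose $dw=w_{xx}dt+g\,dB_t$, where $w(0,y)=\varepsilon e_1\sin\pi y$, $0<\varepsilon\leq1$, and $|g|\leq N_3\min\{1,|w|^{0.99}\}$. With probability tending to $1$ as $k_1\to\infty$, at a rate depending only on $N_3$, the following holds for all $t\leq1$, $k\geq k_1$ and $x,y\in[0,1]$:
\begin{equation}\label{L}
|w(t,x)|\leq1/\lambda_k,\quad|x-y|\leq\delta_k\quad\Longrightarrow\quad|w(t,x)-w(t,y)|\leq\lambda_k^{-4/3}.
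\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega_K$ be the event that $w$ satisfies \eqref{holder}. By Lemma \ref{standard}(ii), its probability is uniformly close to $1$ for large $K$. Fix $K$ and write $\delta=\delta_k$, so that $1/\lambda_k=\delta^{2/3}$ and $\lambda_k^{-4/3}=\delta^{8/9}$.

Fix $t,x,y$ with $|x-y|\leq2\delta$. Up to an error of at most $2\pi\delta$, the increment $w(t,x)-w(t,y)$ equals $M_t$, where
\[
M_{t'}=\int_0^{t'}\!\!\int_I\big(G_{t-s}(x,z)-G_{t-s}(y,z)\big)g(s,z)\,B(dz\,ds),\qquad t'\leq t .
\]
On the event $\Omega'=\Omega_K\cap\{|w(t,x)|\leq2\delta^{2/3}\}$ we have
\[
|g(t-s,z)|^2\leq N(\delta+s^{1/2}+|x-z|)^{0.9}.
\]
Recall that $|\partial_x^lG_s(x,z)|\leq Ns^{-(1+l)/2}e^{-|x-z|^2/(Ns)}$ for $l=0,1$ and $s\leq1$. Hence, on $\Omega'$, the quadratic variation of $M$ is at most
\[
N\int_0^{\delta^2}\delta^{0.9}s^{-1/2}ds+N\int_{\delta^2}^\infty\delta^2s^{-1.05}ds\leq N\delta^{1.9}.
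\]
A continuous real martingale starting from zero exceeds a level $\ell$ in modulus while its quadratic variation is at most $V$ with probability at most $2e^{-\ell^2/(2V)}$. Therefore
\[
P\big(\Omega'\cap\{|M_t|>\delta^{0.9}\}\big)\leq N\exp(-\delta^{-0.1}/N).
\]
Sum this bound over $t,x,y$ in a grid of mesh $\delta_k^5$, and over $k\geq k_1$. The sum tends to zero as $k_1\to\infty$. On $\Omega_K$, passing to the nearest grid point changes $w$ by at most $\delta$ when $k$ is large. Since $\delta^{0.9}+N\delta\leq\delta^{8/9}$ for small $\delta$, we obtain \eqref{L}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
{\bf Step 1}. Part (i). For $\varepsilon\in(0,1]$, let $w=w^\varepsilon$ be a solution to \eqref{iso} with initial data $\varepsilon e_1\sin\pi y$. We claim that for all $t_1,\eta\in(0,1)$ there is $r_*>0$ such that
\begin{equation}\label{sep}
P\Big(\sup_{t\leq t_1}|w^\varepsilon(t)|_0\geq r_*\Big)\geq1-2\eta,\qquad\forall\,\varepsilon\in(0,1].
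\end{equation}
Here $g=h(|w|)\,\mathrm{Id}$, so $|g|^2=n\|g\|^2\geq2\|g\|^2$. By continuity, (C) holds with $\alpha=1/2$ and $\beta(r)=h(r)/r$.

Choose $K$, independent of $\varepsilon$, so that the event $\Omega_K$ on which $w$ satisfies \eqref{holder} has probability at least $1-\eta$. Take $r_*$ so small that Lemma \ref{escape} gives the bound $\eta t_1$, and that on $\Omega_K$ the inequality $|w(t)|_0\leq r_*$ implies $[w(t)]_{1/4}\leq1$. Let $T$ be the minimum of $t_1$ and the first time (B) fails. Then $P(T=t_1)\leq\bE T/t_1\leq\eta$. On $\Omega_K\cap\{T<t_1\}$ we have $\sup_{t\leq t_1}|w(t)|_0\geq r_*$, which proves \eqref{sep}.

By Lemma \ref{standard}(iii), along some sequence $\varepsilon\to0$ the processes $w^\varepsilon$ converge in law to a solution with zero initial data. The event in \eqref{sep} is closed, so the limit also satisfies \eqref{sep}. Since $\eta$ and $t_1$ are arbitrary, (i) follows.

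{\bf Step 2}. The law in part (ii). It is enough to treat $n=2$. For $n>2$, let $\sigma$ act as the identity on the remaining coordinates, which then solve independent linear equations.

Take $\sigma$ from \eqref{sigma}. Solutions exist by Lemma \ref{standard}(i). For any solution, $\tilde B_t=\int_0^t\sigma(u)\,dB_s$ is a cylindrical Brownian motion by L\'evy's theorem, and $du=u_{xx}dt+d\tilde B_t$. This proves (a). Moreover, $u$ and $B_t=\int_0^t\sigma(u)^Td\tilde B_s$ are both determined by $\tilde B$. Hence the joint law of $(u,B)$ is unique.

{\bf Step 3}. Verification of (C). Fix $u_0$ and $t_0>0$. Let $v$ be as in Lemma \ref{equi}, and let $U$ have the law of $v(t_0)$. Apply Lemma \ref{standard}(i) to the system formed by two copies of \eqref{heat} with the same noise. We obtain solutions $u,\bar u$ with
\[
u(0)=U,\qquad\bar u(0)=U-\varepsilon e_1\sin\pi y .
\]
As in Step 2, $u$ has the law of $v(t_0+\cdot)$. The difference $w=w^\varepsilon=u-\bar u$ has noise coefficient $g=\sigma(u)-\sigma(\bar u)$. This matrix is multiplication by a complex number, so (A) holds. By \eqref{compare}, Lemma \ref{local} applies to $w$.

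Set $\tilde\beta(r)=\beta_k$ for $r\in(1/\lambda_{k+1},1/\lambda_k]$. By \eqref{betak}, $\tilde\beta$ is nonincreasing and
\[
\int_{0}^{1/\lambda_5}\frac{dr}{r\tilde\beta(r)^4}=\frac14\sum_kq^k\beta_k^{-4}<\infty .
\]
Suppose that at some time $t$ the function $u(t)$ satisfies \eqref{E} and $w(t)$ satisfies \eqref{L} for all $j\geq k\geq k_1$, and that $|w(t)|_0\leq1/\lambda_{k_1}$. We show that, if $k_1$ is large, (C) holds at this time with $\tilde\beta$ and a constant $\alpha$ depending only on $\sigma$.

Let $z=w(t,y)\neq0$, and take $k\geq k_1$ such that $r:=|z|\in(\lambda_k^{-5/4},\lambda_k^{-1}]$. Put $J=(y-\delta_k,y+\delta_k)$, so that $|J|\leq r$. By \eqref{L},
\[
|w(t)-z|\leq\lambda_k^{-4/3}<r\qquad\text{on }J\cap[0,1].
\]
Thus $|w(t)|\leq2r$ there, and $J\subset I$ because $w$ vanishes on $\partial I$. Let $D=\theta(u(t))-\theta(u(t)-z)$. By \eqref{compare},
\begin{equation}\label{gD}
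|g(t)|\geq|D|-N\lambda_k^{-1.32}\geq|D|-r\qquad\text{on }J .
\end{equation}

The function $D$ is a series in the exponentials $e^{\pm i\lambda_ju_m(t)}$, $j\geq5$, $m=1,2$. The corresponding coefficients have modulus
\[
\varepsilon_0\beta_j\lambda_j^{-1}|\sin(\lambda_jz_m/2)|\leq\varepsilon_0\beta_jr .
\]
Choose $m$ with $|z_m|\geq r/2$. Since $\lambda_kr\leq1$, the coefficient of $e^{i\lambda_ku_m}$ has modulus at least $\varepsilon_0\beta_kr/(2\pi)$. Multiply $D$ by $e^{-i\lambda_ku_m}$ and average over $J$. Every other term then has its frequency in $\Xi_{\max\{j,k\}}$. By \eqref{E}, for large $k_1$,
\[
\frac1{|J|}\int_J|D|\,dy\geq\varepsilon_0r\Big(\frac{\beta_k}{2\pi}-4\sum_j\beta_j\lambda_{\max\{j,k\}}^{-1/8}\Big)\geq\frac{\varepsilon_0\beta_kr}8 .
\]
On the other hand, $|D|\leq N\varepsilon_0\beta_kr$ by \eqref{mod}. Hence $|D|\geq\varepsilon_0\beta_kr/16$ on a subset of $J$ of measure at least $|J|/(16N)$. Since $\beta_k\to\infty$, \eqref{gD} gives $|g(t)|\geq\varepsilon_0\beta_kr/32$ on this subset. This proves (C).

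{\bf Step 4}. Nonuniqueness. Let $t_1,\eta\in(0,1)$. By Lemmas \ref{standard}(ii), \ref{equi} and \ref{local}, we can choose $K$ and $k_1$, independent of $\varepsilon$, with the following property. With probability at least $1-\eta$, for all $t\leq1$, the process $w$ satisfies \eqref{holder} and \eqref{L}, and $u$ satisfies \eqref{E}.

Choose $r_*\leq1/\lambda_{k_1}$ as in Step 1, now using $\tilde\beta$ and the constant $\alpha$ from Step 3. Let $T$ be the minimum of $t_1$ and the first time one of (B), \eqref{E}, \eqref{L} fails. These conditions define a Borel set of pairs $(u(t),w(t))$, so $T$ is a stopping time. By Step 3 and Lemma \ref{escape}, $\bE T\leq\eta t_1$, and \eqref{sep} follows as before.

Letting $\varepsilon\to0$ along a subsequence, we obtain two solutions with the same noise and the same initial data $U$, which almost surely differ on every interval $[0,t_1]$. Run one solution from $u_0$ up to time $t_0$, and continue it by this pair, using the regular conditional law of $(u,\bar u,B)$ given $U$. This proves (b).

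{\bf Step 5}. Absence of strong solutions. Suppose a strong solution exists on $[0,T]$. Then $u=\Theta(B)$ almost surely on $[0,T]$, for a measurable map $\Theta$. By Step 2 the law of $(u,B)$ is unique, so every solution satisfies the same identity. Any two solutions driven by the same $B$ then coincide on $[0,T]$. This contradicts (b) with $t_0<T$, and (c) follows.
\end{proof}

\end{document}
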